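\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ord}{\mathrm{ord}}

\title{K\"ahler-Einstein metrics on general Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general Fano complete intersection in projective space,
of any dimension and multidegree, admits a K\"ahler-Einstein metric, and
is K-stable unless it is a linear space or a quadric. This solves a
problem in the list of Xu-Zhuang~\cite{XZ26}. It follows from a sharp
numerical criterion for the K-stability of projective space with a
boundary of general hypersurfaces. We also obtain a sharp criterion for
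a class of weighted complete intersections.
\end{abstract}

\maketitle

\section{Introduction}
Let $X\subset\PP^{n+k}$ be a smooth complete intersection of dimension
$n$, cut out by equations of degrees $d_1,\ldots,d_k\geq 2$. It is Fano
when $\sum d_i\leq n+k$, and one would like to know whether it then
carries a K\"ahler-Einstein metric. By Chen-Donaldson-Sun~\cite{CDS15}
and Tian~\cite{Tia15} this is equivalent to K-polystability. For $k=1$,
Tian~\cite{Tia87, Tia00} showed that the Fermat hypersurfaces are
K\"ahler-Einstein, and it follows that so is a general Fano hypersurface
of each degree. This argument depends on the large symmetry group of the
Fermat equation. For equations of different degrees the symmetry is
mostly lost. For instance the only diagonal matrices preserving both the
Fermat quadric and the Fermat cubic are the scalars. The K-stability of
a general Fano complete intersection is Problem 8 in the list of
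Xu-Zhuang~\cite{XZ26}, and our main theorem settles it.

\begin{thm}\label{thm:main}
Suppose that $d_1,\ldots,d_k\geq 2$ and $k+2\leq\sum d_i\leq n+k$. Then
a general complete intersection of multidegree $(d_1,\ldots,d_k)$ in
$\PP^{n+k}$ is K-stable. In particular it admits a K\"ahler-Einstein
metric.
\end{thm}

The lower bound on $\sum d_i$ only removes the quadrics, which are
homogeneous. ``General'' refers to a nonempty Zariski open set of
equations. Our proof does not identify this set, so it does not decide
whether every smooth member is K-stable.

We deduce the theorem from a result about pairs $(\PP^n,\sum c_iD_i)$,
where the $D_i$ are general hypersurfaces of arbitrary degrees. We show
that such a pair is K-semistable as soon as none of the divisors $D_i$
destabilizes it, and we determine when it is K-stable; see
Proposition~\ref{prop:main}. For hyperplanes this is due to
Fujita~\cite{Fuj21}. When the degrees add up to at most $n$,
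Loginov-Zhou~\cite{LoZ23} obtained the same description of the
semistable coefficients under the assumption that the complete
intersections of the $D_i$ are K-semistable.

Earlier results on complete intersections restrict either the degrees or
the Fano index. Nadel~\cite{Nad90}, Arezzo-Ghigi-Pirola~\cite{AGP06} and
Dervan~\cite{Der16} found examples using finite symmetry groups and
covers, including all smooth intersections of two quadrics~\cite{AGP06}.
In index one, Pukhlikov~\cite{Puk10} treated general members of many
families, and Zhuang~\cite{Zhu20} treated all smooth members with $n\geq
10k$. The method of Abban-Zhuang~\cite{AZ22} applies to smooth
hypersurfaces of small index, and Hu~\cite{Hu26} has used it for a class
of complete intersections. Our result has no restriction on the index,
the codimension or the degrees. It also extends to weighted complete
intersections whose degrees are multiples of the weights, where
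instability does occur. Theorem~\ref{thm:weighted} gives the exact
criterion, extending results on weighted hypersurfaces of
Sano-Tasin~\cite{ST24} and Liu-Sano-Tasin~\cite{LST}.

The proof takes two ideas from Datar-Sz\'ekelyhidi~\cite{DS16}. The first
is that stability only needs to be tested equivariantly. We use this in
the form proved by Liu-Zhu~\cite{LZ22} and Zhuang~\cite{Zhu21}, which
lets us pass freely to finite quotients. The second is to write a
twisting term as an average of divisors, and to average the
corresponding inequalities, using that the Futaki invariant is affine in
the twisting. Interpolation of this kind is also familiar from conical
metrics and K-moduli~\cite{LS14, ADL24}. We apply the averaging to the
boundary divisor itself.

To recover symmetry, we specialize the equations to Fermat polynomials
in disjoint blocks of variables. The difficulty is that such a model can
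only be semistable if the blocks are balanced. The number of variables
given to an equation of degree $d_i$ must be proportional to $d_i-1$,
and usually these numbers are not integers. What makes the argument work
is that the block sizes can be traded for the coefficients of a boundary
divisor. Each rounding of the block sizes gives a semistable model with
slightly wrong coefficients. The models are different, but they are all
specializations of the same general divisors. These divisors are
therefore semistable for each of the wrong sets of coefficients, and so
also for their average, which is the set that we want.

In Section~\ref{sec:pairs} we fix definitions, quote the results on
K-stability that we need, and state Proposition~\ref{prop:main}, which
is proved in Section~\ref{sec:proof}. Section~\ref{sec:applications}
contains the applications, including Theorem~\ref{thm:main}. Two
ingredients are postponed. The Fermat models are treated in
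Section~\ref{sec:fermat}, and the facts needed to pass from
semistability to stability in Section~\ref{sec:equality}.

\section{Stability of weighted pairs}\label{sec:pairs}
Let $(V,B)$ be a log Fano pair of dimension $n$. This means that $B$ is
an effective $\QQ$-divisor, $(V,B)$ is klt, and $-(K_V+B)$ is ample. For
a prime divisor $E$ over $V$ we write $A_{V,B}(E)$ for its log
discrepancy, and for an ample $\QQ$-divisor $L$ we let
\[ S_L(E)=\frac{1}{L^n}\int_0^\infty\mathrm{vol}(L-xE)\,dx. \]
This is positive, and homogeneous of degree one in $L$. If $D\sim_\QQ
eL$ is effective, then by Blum-Jonsson~\cite{BJ20}
\begin{equation}\label{eq:Slower}
S_L(E)\geq\frac{\ord_E(D)}{(n+1)e}.
\end{equation}
We define
\[ \beta_{V,B}(E)=A_{V,B}(E)-S_{-K_V-B}(E),\qquad
\delta(V,B)=\inf_E\frac{A_{V,B}(E)}{S_{-K_V-B}(E)}. \]
The following collects the general theory that we will use.

\begin{prop}\label{prop:known}
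Let $(V,B)$ be a log Fano pair.
\begin{enumerate}
\item[(a)] \textup{(\cite{Fuj19, Li17, BX19})} The pair is K-semistable
if and only if $\beta_{V,B}(E)\geq 0$ for all $E$. It is K-stable if and
only if $\beta_{V,B}(E)>0$ for all $E$, and also if and only if it is
K-polystable with finite automorphism group.
\item[(b)] \textup{(\cite[Theorem 4.1]{BX19})} If the pair is
K-semistable and $\beta_{V,B}(E)=0$, then $\ord_E$ is, up to scaling,
the valuation of a nontrivial special test configuration with vanishing
Futaki invariant.
\item[(c)] \textup{(\cite{BLX22, Xu20, BL22, LXZ22})} In a
$\QQ$-Gorenstein family of log Fano pairs over a smooth base, the
K-semistable locus and the K-stable locus are Zariski open.
\item[(d)] \textup{(\cite{LZ22, Zhu21})} Let $\pi:(V,B)\to(V',B')$ be a
finite Galois cover of log Fano pairs with
$K_V+B=\pi^*(K_{V'}+B')$. Then $(V,B)$ is K-semistable, respectively
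K-polystable, if and only if $(V',B')$ is.
\end{enumerate}
\end{prop}

Weighted projective spaces will appear as quotients, and it is simplest
to describe them through their cones. Let $C=\mathrm{Spec}\,R$ be
normal of dimension $n+1$, with $R$ positively graded, and let
$\rho:C\setminus\{0\}\to V=\mathrm{Proj}\,R$ be the quotient map. If
$\Gamma\subset V$ is a prime divisor, then $\rho^*\Gamma$ is a prime
divisor with some multiplicity $m_\Gamma$. The orbifold divisor of $V$
is $B_0=\sum(1-1/m_\Gamma)\Gamma$. There is an ample $\QQ$-divisor $L$
such that each nonzero $f\in R_e$ defines an effective $\QQ$-divisor
$\mathrm{div}(f)\sim_\QQ eL$, whose pullback to the cone is $\{f=0\}$,
counted with multiplicity. To a divisor $\Delta=\sum c_i\{f_i=0\}$ on
$C$ we attach the \emph{quotient pair}
\[ \Big(V,\ B_0+\sum c_i\,\mathrm{div}(f_i)\Big). \]
If the prime divisor over $\Gamma$ has coefficient $c$ in $\Delta$, then
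$\Gamma$ has log discrepancy $(1-c)/m_\Gamma$ in this pair. Since
ramification indices are multiplicative, a graded finite Galois cover of
cones which is crepant for two such divisors induces a crepant finite
Galois cover of the quotient pairs.

Now take $C=\CC^{n+1}$, with coordinates $x_j$ of positive integer
weights $w_j$. Then $-(K_V+B_0)\sim_\QQ(\sum w_j)L$, and we write
$A=A_{V,B_0}$ and $S=S_L$.

\begin{defn}\label{defn:ss}
A \emph{boundary} is a divisor $\Delta=\sum c_i\{f_i=0\}$, where the
$f_i$ are nonzero weighted homogeneous polynomials of degrees $e_i>0$,
and the $c_i\geq 0$ are rational. Its \emph{level} is
\[ t(\Delta)=\frac{\sum w_j-\sum c_ie_i}{n+1}. \]
For a prime divisor $E$ over $V$ we set
\begin{equation}\label{eq:beta}
\beta_\Delta(E)=A(E)-\sum c_i\,\ord_E(\mathrm{div}(f_i))
-(n+1)\,t(\Delta)\,S(E).
\end{equation}
We call $\Delta$ \emph{semistable} if $t(\Delta)\geq 0$ and
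$\beta_\Delta(E)\geq 0$ for all $E$.
\end{defn}

At level zero, this says that the quotient pair is log canonical. At
positive level it says that the quotient pair is a K-semistable log Fano
pair. Note that the klt condition is then automatic, because $S(E)>0$.

\begin{lem}\label{lem:ops}
Semistability has the following properties.
\begin{enumerate}
\item[(i)] For fixed weights, a convex combination of semistable
boundaries is semistable.
\item[(ii)] Fix the weights, the degrees $e_i$ and the coefficients
$c_i$, so that the level is positive. The tuples $(f_i)$ giving a
semistable boundary form a Zariski open set.
\item[(iii)] Let $q_j$ be positive integers, and give $u_j=x_j^{q_j}$
the weight $q_jw_j$. The boundaries
\begin{align*}
\Delta&=\sum b_j\{x_j=0\}+\sum c_i\{f_i(x_0^{q_0},\ldots,x_n^{q_n})=0\},\\
\Delta'&=\sum\Big(1-\frac{1-b_j}{q_j}\Big)\{u_j=0\}
+\sum c_i\{f_i(u_0,\ldots,u_n)=0\}
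\end{align*}
have the same level. If it is positive, then $\Delta$ is semistable if
and only if $\Delta'$ is.
\end{enumerate}
\end{lem}
\begin{proof}
The level and the expression \eqref{eq:beta} are affine in $\Delta$,
which gives (i). For (ii), the klt condition is open, and on the klt
locus we apply Proposition~\ref{prop:known}(c). In (iii) the levels
agree because $\frac{1-b_j}{q_j}\cdot q_jw_j=(1-b_j)w_j$. The map
$x\mapsto u$ is Galois, and it is crepant for $\Delta$ and $\Delta'$. So
one quotient pair is klt if and only if the other is, and we can apply
Proposition~\ref{prop:known}(d).
\end{proof}

Our basic supply of semistable boundaries is the following. The proof is
given in Section~\ref{sec:fermat}.

\begin{prop}\label{prop:fermat}
Let $t\in(0,1)$ be rational and $s=1-t$. Let $e_i\geq 1$ and $m_i\geq 0$
be integers, for $1\leq i\leq k$, such that
\begin{equation}\label{eq:slack}
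s(m_i-1)\leq e_i-1.
\end{equation}
Take coordinates $z_i$ of weight $e_i$, and $x_{ij}$ of weight $1$ for
$1\leq j\leq m_i$. Then
\[ \sum_{i=1}^k\Big(1-\frac{t}{e_i}\Big)\{z_i=0\}
+\sum_{i=1}^k\frac{sm_i}{e_i}\Big\{z_i=\sum_{j=1}^{m_i}x_{ij}^{e_i}\Big\} \]
is a semistable boundary of level $t$.
\end{prop}

\subsection*{Hypersurfaces in projective space}
When all the weights are $1$ we have $V=\PP^n$ and $B_0=0$. Let
$D_1,\ldots,D_r\subset\PP^n$ be hypersurfaces of degrees
$e_1,\ldots,e_r\geq 1$, where $r\geq 1$. The level of $\sum c_iD_i$ is
\[ t(c)=1-\frac{1}{n+1}\sum_{i=1}^r c_ie_i. \]
Our most general result on such pairs is the following.

\begin{prop}\label{prop:main}
There is a nonempty Zariski open set of tuples $(D_1,\ldots,D_r)$ for
which the following holds, for all rational $c_i>0$ with $t(c)>0$. The
pair $(\PP^n,\sum c_iD_i)$ is a K-semistable log Fano pair if and only
if
\begin{equation}\label{eq:criterion}
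(1-c_i)e_i\geq t(c)\quad\text{for all } i.
\end{equation}
It is K-stable if and only if all of these inequalities are strict, and
we are not in the exceptional case where $r\leq n$ and the degrees are
$2,1,\ldots,1$ in some order.
\end{prop}

The statement about stability will rely on the next result, which is
proved in Section~\ref{sec:equality}.

\begin{prop}\label{prop:equality}
Suppose that the $D_i$ are smooth, that $\sum D_i$ has simple normal
crossings, and that any two quadrics among the $D_i$ span a pencil with
$n+1$ distinct singular members. Suppose that a prime divisor $E$ over
$\PP^n$ satisfies
\[ A(E)=(n+1)S(E),\qquad \ord_E(D_i)=e_iS(E)\quad\text{for all } i. \]
Then $r\leq n$, all the $e_i$ are at most $2$, and at most one of them
equals $2$.
\end{prop}

\section{Proof of the main result}\label{sec:proof}
We now prove Proposition~\ref{prop:main}. The hypotheses on the $D_i$ in
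Proposition~\ref{prop:equality} hold for a general tuple, and we assume
them throughout. If $E$ is a component of $D_i$, then \eqref{eq:Slower}
gives
\[ \beta_{\sum c_jD_j}(E)\leq 1-c_i-\frac{t(c)}{e_i}. \]
So \eqref{eq:criterion} is necessary for K-semistability, and the strict
inequalities are necessary for K-stability. We have to prove the
converse statements.

\subsection{The semistable case.}
The main step is the situation where all the inequalities
\eqref{eq:criterion} are equalities.

\begin{lem}\label{lem:extreme}
Let $t\in(0,1)$ be rational, and let $D_1,\ldots,D_k\subset\PP^n$ be
general hypersurfaces of degrees $e_1,\ldots,e_k$. If the boundary
$\sum(1-t/e_i)D_i$ has level $t$, then it is semistable.
\end{lem}
\begin{proof}
Write $s=1-t$ and $N=n+1-k$. The assumption on the level says that
$(n+1)s=\sum(e_i-t)$, or equivalently $Ns=\sum(e_i-1)$. So $N\geq 0$,
and the rational numbers
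\[ \mu_i=\frac{e_i-1}{s} \]
add up to $N$.

We work on $\CC^{n+1}$ with coordinates $x_1,\ldots,x_N$ of weight $1$,
and $z_1,\ldots,z_k$ of weights $e_1,\ldots,e_k$. Let
$g=(g_1,\ldots,g_k)$ range over the vector space of tuples of forms in
$x$ of degrees $e_1,\ldots,e_k$. For a rational vector $\nu$ with
$\nu_i\geq 0$ and $\sum\nu_i=N$, we define
\[ \Delta(g,\nu)=\sum_{i=1}^k\Big(1-\frac{t}{e_i}\Big)\{z_i=0\}
+\sum_{i=1}^k\frac{s\nu_i}{e_i}\{z_i=g_i(x)\}. \]
This is affine in $\nu$, and it has level $t$.

Consider the polytope
\[ Q=\Big\{\nu\,:\,\lfloor\mu_i\rfloor\leq\nu_i\leq\lceil\mu_i\rceil,\
\sum\nu_i=N\Big\}, \]
which contains $\mu$. At a vertex of $Q$ all coordinates but at most one
are at an endpoint of their range. Since $N$ is an integer, each vertex
$m$ is therefore an integer vector. It satisfies $m_i-1<\mu_i$, which
implies \eqref{eq:slack}. Divide the variables $x_1,\ldots,x_N$ into
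blocks of sizes $m_1,\ldots,m_k$, and let $g_i$ be the Fermat polynomial
of degree $e_i$ in the $i$th block. By Proposition~\ref{prop:fermat},
$\Delta(g,m)$ is semistable for this choice of $g$. By
Lemma~\ref{lem:ops}(ii) it is then semistable for all $g$ in a nonempty
Zariski open set $U_m$.

There are finitely many vertices, so we can choose one $g$ lying in all
of the $U_m$. Lemma~\ref{lem:ops}(i) shows that $\Delta(g,\mu)$ is
semistable. In the weighted homogeneous coordinates $x$ and
$u_i=z_i-g_i(x)$ we have
\[ \Delta(g,\mu)=\sum\Big(1-\frac{t}{e_i}\Big)\{u_i+g_i(x)=0\}
+\sum\Big(1-\frac{1}{e_i}\Big)\{u_i=0\}. \]
We now substitute $u_i=y_i^{e_i}$, with $y_i$ of weight $1$. By
Lemma~\ref{lem:ops}(iii), the boundary
\[ \sum\Big(1-\frac{t}{e_i}\Big)\{y_i^{e_i}+g_i(x)=0\} \]
on $\PP^n$ is semistable. One more application of
Lemma~\ref{lem:ops}(ii) gives the result for general hypersurfaces.
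\end{proof}

Returning to $D_1,\ldots,D_r$, let
\[ P=\big\{c\in\mathbf{R}^r\,:\,t(c)\geq 0,\ \ c_i\geq 0\text{ and }
(1-c_i)e_i\geq t(c)\text{ for all } i\big\}. \]
This is a rational polytope contained in $[0,1]^r$. We claim that if $c$
is a vertex of $P$, then $\sum c_iD_i$ is semistable for general $D_i$.
If $t(c)=1$ then $c=0$, and $\PP^n$ is K-semistable. If $t(c)=0$, then
the pair is log canonical, since $\sum D_i$ has simple normal crossings
and $c_i\leq 1$.

Suppose then that $0<t(c)<1$. For a given $i$ the equalities $c_i=0$ and
$(1-c_i)e_i=t(c)$ cannot both hold, since $e_i\geq 1$. At a vertex at
least $r$ of the defining inequalities are equalities, so for each $i$
exactly one of these two holds. After discarding the divisors with
$c_i=0$ we are in the situation of Lemma~\ref{lem:extreme}, and the
claim follows.

We restrict to the nonempty Zariski open set of tuples $(D_i)$ for which
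the claim holds at all the vertices. For each $E$, formula
\eqref{eq:beta} defines an affine function
\begin{equation}\label{eq:affine}
c\mapsto\big[A(E)-(n+1)S(E)\big]
+\sum_{i=1}^r c_i\big[e_iS(E)-\ord_E(D_i)\big].
\end{equation}
It is nonnegative at the vertices of $P$, and so on all of $P$. This
proves the first part of Proposition~\ref{prop:main}.

\subsection{The stable case.}
Suppose that $c_i>0$, $t(c)>0$, and that the inequalities
\eqref{eq:criterion} are strict. Then $c$ is an interior point of $P$.
If the pair is not K-stable, then for some $E$ the function
\eqref{eq:affine} vanishes at $c$. Being nonnegative on $P$, it vanishes
identically. Thus $E$ satisfies the hypotheses of
Proposition~\ref{prop:equality}, and so $r\leq n$, and the degrees are
either $1,\ldots,1$ or $2,1,\ldots,1$. In the first case the strict
inequalities read $c_i<\frac{1}{n+1}\sum_j c_j$. Adding them gives
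$r>n+1$, a contradiction. The second case is the exceptional one.

Conversely, in the exceptional case we have a nondegenerate quadratic
form and at most $n-1$ linear forms on $\CC^{n+1}$. The common kernel of
the linear forms has dimension at least two, and it is nondegenerate by
transversality. Its orthogonal group acts on the pair, which is
therefore not K-stable. This completes the proof of
Proposition~\ref{prop:main}.

\section{Some applications}\label{sec:applications}
We will apply Proposition~\ref{prop:main} to abelian covers of $\PP^n$.
Proposition~\ref{prop:known}(d) only gives K-polystability of the cover,
so we also need to control its automorphisms.

Let $X\subset\PP(a_0,\ldots,a_{n+k})$ be a complete intersection of
dimension $n\geq 1$ and degrees $d_1,\ldots,d_k$. We assume that it is
quasi-smooth, meaning that its cone is smooth away from the origin. We
always regard $X$ as an orbifold, that is as the pair $(X,B_0)$ of
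Section~\ref{sec:pairs}. By adjunction
\[ -(K_X+B_0)\sim_\QQ IL,\qquad I=\sum a_j-\sum d_i. \]
The following is proved in Section~\ref{sec:equality}. For ordinary
complete intersections it is well known, see Benoist~\cite{Ben13}.

\begin{prop}\label{prop:aut}
Suppose that $I>0$, and that $d_i\geq 2a_j$ for all $i,j$. Then
$\mathrm{Aut}(X,B_0)$ is finite, unless $k=1$ and at least two of the
weights equal $d_1/2$.
\end{prop}

\bigskip
\noindent{\bf Complete intersections in projective space}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D_i=\{f_i=0\}\subset\PP^n$ be general hypersurfaces of degrees
$d_i$, and let
\[ X_0=\big\{y_i^{d_i}=f_i(x_0,\ldots,x_n),\ 1\leq i\leq k\big\}
\subset\PP^{n+k}. \]
Since $\sum D_i$ has simple normal crossings, $X_0$ is a smooth complete
intersection. The projection $\pi:X_0\to\PP^n$ is a Galois cover with
group $\prod\mathbf{Z}/d_i$, and
\[ K_{X_0}=\pi^*\Big(K_{\PP^n}+\sum c_iD_i\Big),\qquad
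c_i=1-\frac{1}{d_i}. \]
The level is
\[ t(c)=\frac{n+k+1-\sum d_i}{n+1}\in(0,1), \]
while $(1-c_i)d_i=1$. So the inequalities \eqref{eq:criterion} are
strict. All the degrees are at least two, so the exceptional case could
only occur for a single quadric, which we have excluded.

By Proposition~\ref{prop:main} the pair $(\PP^n,\sum c_iD_i)$ is
K-stable, and by Proposition~\ref{prop:known}(d) the manifold $X_0$ is
K-polystable. Its automorphism group is finite by
Proposition~\ref{prop:aut}, so it is K-stable. By
Proposition~\ref{prop:known}(c) a general complete intersection of the
same multidegree is K-stable. The K\"ahler-Einstein metric is then
provided by \cite{CDS15, Tia15}.
\end{proof}

\bigskip
\noindent{\bf Weighted complete intersections}\\
In the weighted case a coordinate of small weight can destabilize $X$.
This is the Lichnerowicz obstruction of
Gauntlett-Martelli-Sparks-Yau~\cite{GMSY07}. We show that it is the only
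obstruction for the general member, when the degrees are multiples of
the weights. We also compute $\min\{1,\delta\}$, which is the algebraic
counterpart of the greatest lower bound on the Ricci curvature.

\begin{thm}\label{thm:weighted}
Suppose that every $d_i$ is a multiple of every $a_j$, with $d_i>a_j$,
and that $I>0$. Let $a=\min a_j$, and let
$X\subset\PP(a_0,\ldots,a_{n+k})$ be a general complete intersection of
degrees $d_1,\ldots,d_k$. Then
\[ \min\{1,\delta(X,B_0)\}=\min\Big\{1,\frac{(n+1)a}{I}\Big\}. \]
In particular $X$ is K-semistable if and only if $I\leq(n+1)a$. Apart
from the case where $k=1$ and at least two weights equal $d_1/2$, it is
K-stable if and only if $I<(n+1)a$.
\end{thm}
\begin{proof}
The linear systems involved are base point free. So away from the origin
the cone over a general $X$ is smooth and transverse to the coordinate
subspaces. Let $x$ be a coordinate of weight $a$, and let $E$ be a
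component of $\mathrm{div}(x)$ on $X$. By transversality both
$A_{X,B_0}(E)$ and $\ord_E(\mathrm{div}(x))$ equal $1/m_E$. Then
\eqref{eq:Slower} gives
\[ \frac{A_{X,B_0}(E)}{S_{IL}(E)}\leq\frac{(n+1)a}{I}. \]
This is the upper bound for $\delta$. It also shows that K-stability
requires $I<(n+1)a$.

For the converse let $g=\gcd(d_1,\ldots,d_k)$, which is a multiple of
every weight, and let $e_i=d_i/g$. Choose general hyperplanes
$H_0,\ldots,H_n$ and general hypersurfaces $D_i=\{f_i=0\}$ of degrees
$e_i$ in $\PP^n$, and use coordinates with $H_j=\{u_j=0\}$. Give $x_j$
the weight $a_j$ for $0\leq j\leq n$, give $y_i$ the weight $a_{n+i}$,
and define $X_0$ by the equations
\[ y_i^{d_i/a_{n+i}}=f_i\big(x_0^{g/a_0},\ldots,x_n^{g/a_n}\big),
\qquad 1\leq i\leq k. \]
The cone over $X_0$ is obtained from $\CC^{n+1}$ by extracting roots of
the $u_j$ and the $f_i$. Since $\sum H_j+\sum D_i$ has simple normal
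crossings, away from the origin this cone is smooth and transverse to
the coordinate subspaces. It follows that $X_0$ and the nearby complete
intersections form a $\QQ$-Gorenstein family of log Fano pairs. Moreover
$(X_0,B_0)$ is a crepant Galois cover of $(\PP^n,\Delta)$, where
\[ \Delta=\sum_{j=0}^n\Big(1-\frac{a_j}{g}\Big)H_j
+\sum_{i=1}^k\Big(1-\frac{a_{n+i}}{d_i}\Big)D_i. \]
The level of $\Delta$ is $t=I/((n+1)g)$, and $t<1$ since $\Delta\neq 0$.
The left hand sides of \eqref{eq:criterion} for $\Delta$ are the numbers
$a_j/g$, for $0\leq j\leq n+k$. Here we omit any $H_j$ whose coefficient
is zero.

Let $\delta_0=\min\{1,(n+1)a/I\}$. Following \cite{DS16}, we use an
average of hyperplanes in place of a twisting form. Take further general
hyperplanes $H'_1,\ldots,H'_K$, and set
\[ \Delta'=\Delta+b\sum_{l=1}^KH'_l,\qquad
b=\frac{(n+1)t(1-\delta_0)}{K}. \]
If $\delta_0=1$ this is just $\Delta$. The level of $\Delta'$ is
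$\delta_0t\leq a/g$, and for large $K$ we also have
$1-b\geq\delta_0t$. By Proposition~\ref{prop:main} the pair
$(\PP^n,\Delta')$ is K-semistable.

The $H'_l$ pull back to weighted forms $h_l$ of degree $g$. Write
$B=B_0+b\sum\mathrm{div}(h_l)$. By Proposition~\ref{prop:known}(d) the
pair $(X_0,B)$ is K-semistable. Keeping the $h_l$ fixed and varying the
equations, we find that $(X,B)$ is K-semistable for general $X$. Since
$-(K_X+B)\sim_\QQ\delta_0IL$, every $E$ over $X$ satisfies
\[ A_{X,B_0}(E)\geq A_{X,B}(E)\geq\delta_0S_{IL}(E). \]
Thus $\delta(X,B_0)\geq\delta_0$.

Finally suppose that $I<(n+1)a$, so that the inequalities
\eqref{eq:criterion} for $\Delta$ are strict. The $e_i$ have no common
factor, so either some $e_i\geq 3$, or some $e_i=1$. In the latter case
$g=d_i$ exceeds every weight, and all $n+1$ hyperplanes $H_j$ appear in
$\Delta$. Either way we are not in the exceptional case of
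Proposition~\ref{prop:main}. So $(\PP^n,\Delta)$ is K-stable and
$(X_0,B_0)$ is K-polystable. By Proposition~\ref{prop:aut} it is
K-stable, and by openness so is the general member.
\end{proof}

For example, a general $n$-dimensional intersection of degrees $4$ and
$6$ in $\PP(1,1,2,\ldots,2)$ has $I=2n-6$. It is K-stable for $n=4,5,6$,
K-semistable but not K-stable for $n=7$, and has
$\delta=(n+1)/(2n-6)<1$ for $n\geq 8$.

\bigskip
\noindent{\bf Conical metrics on projective space}\\
A K-stable log Fano pair admits a weak K\"ahler-Einstein metric, see
Liu-Xu-Zhuang~\cite{LXZ22}, and for a log smooth pair this has cone
singularities by Guenancia-P\u{a}un~\cite{GP16}. Outside the exceptional
case, Proposition~\ref{prop:main} therefore gives a K\"ahler-Einstein
metric on $\PP^n$ with cone angles $2\pi(1-c_i)$ along general
hypersurfaces $D_i$, for all rational $c_i>0$ with $t(c)>0$ which
satisfy \eqref{eq:criterion} strictly. For $n=1$ this is the classical
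condition for spherical metrics with cone angles less than $2\pi$.

\section{Stability of the Fermat models}\label{sec:fermat}
In this section we prove Proposition~\ref{prop:fermat}. After taking a
finite quotient, we write the boundary as an average of toric ones. With
a single block this amounts to a special case of Fujita's
theorem~\cite{Fuj21}. The averaging over bases of linear forms is
analogous to Barthe's description~\cite{Bar98} of the exponents in the
Brascamp-Lieb inequality.

\begin{lem}\label{lem:toric}
Let $u_0,\ldots,u_n$ be coordinates with positive integer weights $w_j$,
and let $t\in(0,1)$ be rational. Then $\sum(1-t/w_j)\{u_j=0\}$ is
semistable.
\end{lem}
\begin{proof}
Substitute $u_j=x_j^{w_j}$, with $x_j$ of weight $1$. By
Lemma~\ref{lem:ops}(iii) it is enough to show that $(1-t)\sum\{x_j=0\}$
is semistable on $\PP^n$. This is a convex combination of $0$ and
$\sum\{x_j=0\}$. The first is semistable because $\PP^n$ is
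K\"ahler-Einstein. The second has level zero and is log canonical.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fermat}]
There are $k+\sum m_i$ coordinates, and the level is
\[ \frac{\sum(m_i+e_i)-\sum(e_i-t)-s\sum m_i}{k+\sum m_i}=t. \]
Put $u_{ij}=x_{ij}^{e_i}$ and $\gamma_i=1-t/e_i>0$. By
Lemma~\ref{lem:ops}(iii), it is enough to prove the semistability of
$\Delta'=\sum_i\Delta'_i$, where
\[ \Delta'_i=\gamma_i\{z_i=0\}
+\Big(1-\frac{1}{e_i}\Big)\sum_{j=1}^{m_i}\{u_{ij}=0\}
+\frac{sm_i}{e_i}\Big\{z_i-\sum_{j=1}^{m_i}u_{ij}=0\Big\}. \]
The $m_i+1$ coordinates in the $i$th block now all have weight $e_i$.
The divisor $\Delta'_i$ involves a list of $m_i+2$ linear forms in these
coordinates, and omitting any one of them leaves a basis. When $m_i=0$
the list consists of two copies of $z_i$.

Write the coefficient of a form $\ell$ in this list as
$\gamma_i(1-p_\ell)$. Explicitly,
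\[ \gamma_ip_\ell=\begin{cases}
0,&\ell=z_i,\\
s/e_i,&\ell=u_{ij},\\
\gamma_i-sm_i/e_i,&\ell=z_i-\sum_ju_{ij}.
\end{cases} \]
The last value equals $(e_i-1-s(m_i-1))/e_i$, which is nonnegative by
\eqref{eq:slack}. The $m_i+2$ values add up to $\gamma_i$. So the
$p_\ell$ form a probability distribution on the $i$th list.

For a choice $\sigma=(\sigma_1,\ldots,\sigma_k)$ of one form from each
list, define
\[ \Delta_\sigma=\sum_{i=1}^k\gamma_i\sum_{\ell\neq\sigma_i}\{\ell=0\}, \]
where the inner sum is over the other entries of the $i$th list. The
forms appearing in $\Delta_\sigma$ are a system of weighted homogeneous
coordinates, and a form of weight $e_i$ has coefficient $1-t/e_i$. By
Lemma~\ref{lem:toric}, $\Delta_\sigma$ is semistable. Comparing
coefficients, we have
\[ \Delta'=\sum_\sigma p_{\sigma_1}\cdots p_{\sigma_k}\,\Delta_\sigma, \]
and so $\Delta'$ is semistable by Lemma~\ref{lem:ops}(i).
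\end{proof}

\section{The equality case and finiteness of automorphisms}
\label{sec:equality}
It remains to prove Propositions~\ref{prop:equality} and \ref{prop:aut}.

\subsection*{Proof of Proposition~\ref{prop:equality}}
The first hypothesis on $E$ says that $\beta_{\PP^n}(E)=0$. Since
$\PP^n$ is K-polystable, the test configuration in
Proposition~\ref{prop:known}(b) is a product. So $\ord_E$ is induced by
a one-parameter subgroup of $\mathrm{PGL}(n+1)$. In suitable homogeneous
coordinates $x_j$, with rational weights $\lambda_j$ that are not all
equal, the order along $E$ of a form is then the least weight of its
monomials, and $S(E)$ is the mean of the $\lambda_j$.

Subtract this mean from the weights, so that $\sum\lambda_j=0$ and
$\lambda\neq 0$. If $D_i=\{f_i=0\}$, then the second hypothesis on $E$
implies that every monomial of $f_i$ has nonnegative weight. Let $f_i^0$
be the part of $f_i$ of weight zero. The tuple $(f_i^0)$ is the limit of
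$(f_i)$ under a one-parameter subgroup of $\mathrm{SL}(n+1)$, and it is
fixed by this subgroup. In particular all $\mathrm{SL}(n+1)$-invariant
polynomials take the same values on the two tuples.

Choose $j$ with $\lambda_j<0$. No $f_i$ contains the monomial
$x_j^{e_i}$, so the $j$th coordinate point lies on all of the $D_i$.
Since they have normal crossings, $r\leq n$.

Suppose that some $e_i\geq 3$. The form $f_i^0$ has the same
discriminant as $f_i$, so it defines a smooth hypersurface. Its partial
derivatives are then a regular sequence of forms of degree at least two,
and they have no nonzero relation with linear coefficients. This
contradicts the identity
\[ \sum_j\lambda_jx_j\frac{\partial f_i^0}{\partial x_j}=0. \]

Suppose finally that $f_1$ and $f_2$ are both quadrics, and identify
them with symmetric matrices. We have
$\det(f_1^0-\tau f_2^0)=\det(f_1-\tau f_2)$, and this polynomial in
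$\tau$ has $n+1$ distinct roots. So $(f_2^0)^{-1}f_1^0$ has $n+1$
distinct eigenlines, and $f_2^0$ is nondegenerate on each of them. A
linear map preserving both forms acts on each eigenline by $\pm 1$. The
stabilizer of $(f_1^0,f_2^0)$ is therefore finite, which is again a
contradiction. \qed

\subsection*{Proof of Proposition~\ref{prop:aut}}
The automorphism group of a log Fano pair is a linear algebraic group,
so it is enough to show that every holomorphic vector field on the
orbifold $X$ vanishes. Let $C=\mathrm{Spec}\,R$ be the cone over $X$,
with equations $F_1,\ldots,F_k$. The sheaf of $\CC^*$-invariant vector
fields on $C\setminus\{0\}$ is an extension of the orbifold tangent
sheaf of $X$ by $\mathcal{O}_X$. Since $H^1(X,\mathcal{O}_X)=0$, a
vector field on $X$ lifts to $C\setminus\{0\}$. By normality of $C$ the
lift is a derivation of $R$ of degree zero.

We use the following theorem of Wahl~\cite{Wah83} and
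Kersken~\cite{Ker84}. For a weighted homogeneous isolated complete
intersection singularity of positive dimension, the module of
derivations is generated by the Euler vector field and the determinants
\[ \det\begin{pmatrix}
\partial_{j_0}&\cdots&\partial_{j_k}\\
\partial_{j_0}F_1&\cdots&\partial_{j_k}F_1\\
\vdots&&\vdots\\
\partial_{j_0}F_k&\cdots&\partial_{j_k}F_k
\end{pmatrix},\qquad j_0<\cdots<j_k. \]
Such a determinant has degree $\sum d_i-(a_{j_0}+\cdots+a_{j_k})$. If
$k\geq 2$ this is at least $(k-1)\max a_j>0$. If $k=1$ it is positive
unless $a_{j_0}=a_{j_1}=d_1/2$. So outside the excluded case, every
derivation of degree zero is a constant multiple of the Euler vector
field, and it induces the zero vector field on $X$. \qed

\end{document}
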